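# Euler-Mahonian statistics for d-complete posets and Macdonald polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** The major index has a product distribution on the set partitions of a given type and, by a theorem of Björner and Wachs, on the linear extensions of every labelled tree. We extend this theorem to arbitrary labellings of all d-complete posets. The labellings are grouped according to an ordered set partition and weighted by a generalized descent number. We prove that the generating function of each group is the hook product times a polynomial with nonnegative coefficients, palindromic in the descent variable. For Young diagrams these polynomials assemble into a Schur positive symmetric function with one parameter for each diagonal, which specializes to the Macdonald polynomial. This refines Macdonald positivity and the $q,t$-symmetry simultaneously, and gives new proofs of both.

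## 1. Introduction

### 1.1. Mahonian and Euler-Mahonian statistics

Let $M$ be a multiset of size $n$ with $k_i$ copies of the letter $i$, and let $\mathfrak S_M$ be the set of its rearrangements. A word $w\in\mathfrak S_M$ encodes an ordered set partition of $[n]$, whose $i$th block consists of the positions of $i$. We write $\operatorname{des}(w)$ and $\operatorname{MAJ}(w)$ for the number and the sum of the positions $a$ with $w_a>w_{a+1}$. MacMahon [20] showed that MAJ has the same distribution as the inversion number. Statistics distributed like MAJ are called *Mahonian*, and pairs distributed like $(\operatorname{des},\operatorname{MAJ})$ are called *Euler-Mahonian*.

Liu [15, 16] proved that eight classical Mahonian statistics and four Euler-Mahonian pairs remain equidistributed on the set partitions of a given type. After standardization, these set partitions are the linear extensions of a labelled rooted tree. Their common Mahonian distribution is therefore given by the formula of Björner and Wachs [1], which holds for *every* labelling $\omega$ of a rooted tree $P$:
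$$\sum_{\pi\in\mathcal L(P,\omega)}q^{\operatorname{MAJ}(\pi)}=q^{\operatorname{MAJ}(P,\omega)}\frac{[n]_q!}{\prod_{u\in P}[h_u]_q}.\tag{1.1}$$
Here $\mathcal L(P,\omega)$ is the set of linear extensions, read as words in the labels, and the $h_u$ are the hook lengths. As usual, $[k]_q=1+q+\dots+q^{k-1}$ and $[k]_q!=[1]_q\cdots[k]_q$. When $P$ is a chain, $\operatorname{MAJ}(P,\omega)$ is the ordinary major index.

Hook formulas are known for the larger class of d-complete posets [22], which contains all Young diagrams and shifted diagrams. These formulas concern natural labellings, and they fail for arbitrary ones. For example, one labelling of the $2\times2$ square has linear extensions $1243$ and $1423$. Its generating function $q^2+q^3$ is not divisible by the hook quotient $1+q^2$. However, exchanging the two labels on the main diagonal gives $q^4+q^5$, and the sum of the two is $(q^2+q^3)(1+q^2)$. We prove that such a factorization always holds, with a nonnegative first factor.

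### 1.2. Macdonald polynomials

The main two-parameter extension of this subject is the family $H_\mu=\sum_\lambda K_{\lambda\mu}(q,t)s_\lambda$ of transformed Macdonald polynomials [19, VI.8]. It has two central properties:
$$K_{\lambda\mu}(q,t)\in\mathbb N[q,t],\qquad K_{\lambda\mu}(q,t)=K_{\lambda'\mu'}(t,q).\tag{1.2}$$
The first is Haiman's theorem [9]. The formula of Haglund, Haiman and Loehr [8] turns the second into an equidistribution theorem whose one-row case is MacMahon's. Bijective proofs of it were found by Gillespie [6] in special cases, and recently in general by Hawkes [10] and Loehr [17].

The formula of [8] treats rows and columns differently. It has Schur positive refinements with more parameters [7, 14], but these do not retain the symmetry. We show that our extension of (1.1), applied to Young diagrams, refines $H_\mu$ while retaining both properties in (1.2).

## 2. Main results

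### 2.1. Definitions and the main results

We turn d-complete posets upside down, so that roots are least elements. Let $P$ be a ranked poset with $n$ elements and a least element. Let $c:P\to I$ be a coloring onto the vertex set of a tree. Form $\hat P$ by adjoining a new least element $\hat0$ with a new color $*$, adjacent only to the color of the least element of $P$. We call $P$ a *colored d-complete poset* if the following hold.

- **(D1)** Elements with equal or adjacent colors are comparable, and the two elements of a cover relation have adjacent colors.
- **(D2)** Between two consecutive elements of color $i$ lie exactly two elements with colors adjacent to $i$.
- **(D3)** Below the least element of color $i\in I$ lies exactly one element of $\hat P$ with color adjacent to $i$.

Every connected d-complete poset has such a coloring [22, 26]. In a rooted tree each element has its own color. In a Young diagram the cell in row $a$ and column $b$ is colored by its content $b-a$.

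Let $M=\{i^{k_i}:i\in I\}$ be the multiset of colors of $P$. Put $\langle i,i\rangle=2$, put $\langle i,j\rangle=-1$ for adjacent colors, and put $\langle i,j\rangle=0$ otherwise. We extend this form bilinearly to formal sums of colors, and we set $\beta=\sum_{u\in\hat P}c(u)$.

A *labelling* is a bijection $\omega:P\to[n]$. Its *word* $w(\omega)\in\mathfrak S_M$ lists the colors of the elements labelled $1,\dots,n$. An *inversion* of $\omega$ is a pair $u<u'$ with $\omega(u)>\omega(u')$. Define
$$\operatorname{des}(\omega)=-\sum_{\text{inversions }(u,u')}\langle c(u),c(u')\rangle .$$
Thus an inversion counts $1$ if its colors are adjacent and $-2$ if they are equal. For a chain this is the usual descent number.

A *$(P,\omega)$-partition* is an order-preserving map $f:P\to\mathbb N$ that is strict on every inversion. Let $\Omega_\omega(z)$ be the sum of $z^f=\prod_u z_{c(u)}^{f(u)}$ over these maps. For a natural labelling, the multivariate hook formula states that
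$$\Omega_\omega(z)=\prod_{u\in P}\frac1{1-z^{h(u)}},\tag{2.1}$$
where $z^{h(u)}$ is a monomial of degree $h_u$. For trees and Young diagrams this monomial records the colors in the hook of $u$. The formula is due to Gansner [5] for Young diagrams and to Peterson and Proctor in general; see [21] for a proof.

For $w\in\mathfrak S_M$ define
$$\Phi_w(v,z)=\prod_{u\in P}(1-z^{h(u)})\sum_{w(\omega)=w}v^{\operatorname{des}(\omega)}\,\Omega_\omega(z).$$

**Theorem 2.1.** *For every colored d-complete poset and every $w\in\mathfrak S_M$, the series $\Phi_w$ lies in $\mathbb N[v^{\pm1},z]$. Its coefficients sum to $\prod_i k_i!$.*

**Theorem 2.2.** *The coefficient of $z^\gamma$ in $\Phi_w$ is palindromic with center $v^{\langle\beta,\gamma\rangle}$. Equivalently, $\Phi_w$ is fixed by the substitution $v\mapsto v^{-1}$, $z_i\mapsto v^{2\langle\beta,i\rangle}z_i$.*

Let $\operatorname{COMAJ}(\pi)$ be the major index of the reverse complement of $\pi$. It takes the place of MAJ because our roots are at the bottom. Setting every $z_i=q$ and using [25, Section 3.15], we obtain the following.

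**Corollary 2.1.** *For every $w\in\mathfrak S_M$,*
$$\sum_{w(\omega)=w}v^{\operatorname{des}(\omega)}\sum_{\pi\in\mathcal L(P,\omega)}q^{\operatorname{COMAJ}(\pi)}=\Phi_w(v,q)\,\frac{[n]_q!}{\prod_u[h_u]_q},\qquad \Phi_w(v,q)\in\mathbb N[v^{\pm1},q].$$

For a tree, each word comes from one labelling and $\Phi_w$ is a monomial, as in (1.1). Table 1 gives the first example that is not a tree.

| $w$ | $\Phi_w$ |
|---|---|
| $0{+}{-}0,\ \ 0{-}{+}0$ | $1+v^2z_-z_0^2z_+$ |
| $00{+}{-},\ \ 00{-}{+}$ | $(1+v^2)z_0$ |
| ${+}{-}00,\ \ {-}{+}00$ | $(1+v^2)z_-z_0z_+$ |
| ${\pm}00{\mp}$ | $(1+v^2)z_0z_\pm$ |
| $0{\mp}0{\pm}$ | $vz_0(1+z_\mp)$ |
| ${\pm}0{\mp}0$ | $vz_0z_\pm(1+z_\mp)$ |

*Table 1. The polynomials $\Phi_w$ for the $2\times2$ square, with colors $-,0,+$.*

**Remark 2.1.** Our proofs are algebraic. We do not obtain an explicit statistic on the $\prod_i k_i!$ labellings whose distribution is $\Phi_w$.

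### 2.2. Multivariate $q,t$-Kostka polynomials

Let $P$ be the Young diagram of a partition $\mu$ of $n$, and put $\kappa=v^2$. For a labelling $\omega$, let $A$, $A'$ and $S$ count the inversions $(u,u')$ with $c(u')-c(u)$ equal to $1$, $-1$ and $0$, respectively. Then $\operatorname{des}(\omega)=A+A'-2S$. Define
$$\operatorname{INV}(\omega)=A-S.$$

We standardize a filling $\sigma:\mu\to\{1,2,\dots\}$ by numbering equal entries in order of increasing content. Equal entries on the same diagonal are numbered from its outer end inwards. Set
$$\mathcal H_\mu(X;\kappa,z)=\prod_{u\in\mu}(1-z^{h(u)})\sum_\sigma\kappa^{\operatorname{INV}(\operatorname{std}\sigma)}\,\Omega_{\operatorname{std}\sigma}(z)\prod_u x_{\sigma(u)}.$$

**Theorem 2.3.** *The series $\mathcal H_\mu$ is symmetric in $X$. Write $\mathcal H_\mu=\sum_\lambda\mathcal K_{\lambda\mu}(\kappa,z)s_\lambda$. Then:*

*(i) $\mathcal K_{\lambda\mu}\in\mathbb N[\kappa^{\pm1},z]$.*

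*(ii) $\mathcal K_{\lambda\mu}(\kappa,z)=\mathcal K_{\lambda'\mu'}(\kappa^{-1},z')$, where $z'_{-i}=\kappa^{\langle\beta,i\rangle}z_i$ and $\beta$ is formed from $\mu$.*

*(iii) Put $\kappa=q/t$. Put $z_i=t$ if some row of $\mu$ ends on diagonal $i$, and $z_i=q$ otherwise. Then $\mathcal K_{\lambda\mu}$ becomes $K_{\lambda\mu}(q,t)$.*

**Example 2.1.** In the notation of Table 1,
$$\begin{aligned}\mathcal H_{22}={}&\kappa^{-1}z_-z_0\,s_4+z_0(1+z_-+z_-z_+)\,s_{31}+(1+\kappa z_-z_0^2z_+)\,s_{22}\\&+\kappa z_0(1+z_++z_-z_+)\,s_{211}+\kappa^2z_0z_+\,s_{1111}.\end{aligned}$$
Taking $\kappa=q/t$, $z_-=q$ and $z_0=z_+=t$ gives
$$H_{22}=t^2s_4+(t+qt+qt^2)s_{31}+(1+q^2t^2)s_{22}+(q+qt+q^2t)s_{211}+q^2s_{1111}.$$

The symmetry in (ii) in fact holds separately for each ordered set partition; see (7.2).

### 2.3. Structure of the paper

Section 3 characterizes the family $(\Phi_w)$ by linear relations. Section 4 constructs a module whose character satisfies these relations, and deduces Theorems 2.1 and 2.2. Section 5 proves part (i) of Theorem 2.3. Section 6 establishes a degree bound, and Section 7 proves parts (ii) and (iii).

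## 3. Relations for the distribution of des

Let $\hat M=M\cup\{*\}$. For $w\in\mathfrak S_{\hat M}$, put $\varphi(w)=\sum v^{\operatorname{des}(\omega)}z^f$. The sum runs over the labellings $\omega$ of $\hat P$ with word $w$ and the $(\hat P,\omega)$-partitions $f$ with $f(\hat0)=0$. Then
$$\Phi_w=\prod_u(1-z^{h(u)})\,\varphi(*w)\qquad(w\in\mathfrak S_M).$$
Put $\zeta_i=v^{\langle\beta,i\rangle}z_i$, and let $\mathbb F$ be the fraction field of $\mathbb Q(v)[[z]]$.

**Definition 3.1.** A *trace* is a function $\phi:\mathfrak S_{\hat M}\to\mathbb F$ such that, for all words $a,b$ for which the terms are defined,

- **(R1)** $\phi(a\,ij\,b)=\phi(a\,ji\,b)$ if $\langle i,j\rangle=0$;
- **(R2)** $\phi(a\,iij\,b)+\phi(a\,jii\,b)=(v+v^{-1})\,\phi(a\,iji\,b)$ if $\langle i,j\rangle=-1$;
- **(R3)** $\phi(ia)=\zeta_i\,\phi(ai)$ for $i\in I$.

The main result of this section is the following proposition.

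**Proposition 3.1.** *The function $\varphi$ is a trace, and every trace is a scalar multiple of $\varphi$.*

We begin with two observations. Fix $i\in I$, and call a letter *relevant* if it is equal or adjacent to $i$. By (D1)–(D3), the relevant letters of any linear extension of $\hat P$, up to the last $i$, follow the pattern
$$\circ\;i\;\circ\circ\;i\;\cdots\;\circ\circ\;i,\tag{3.1}$$
where $\circ$ denotes a neighbor of $i$. In particular,
$$\sum_{u'<u}\langle c(u'),c(u)\rangle=-1\qquad(u\in P),\tag{3.2}$$
where the sum is taken in $\hat P$. Also, exchanging two consecutive elements with orthogonal colors turns a linear extension into a linear extension.

Next we recall the quantum shuffle product of functions on words:
$$(\phi\star\phi')(w)=\sum_T v^{-\sum\langle w_a,w_b\rangle}\,\phi(w_T)\,\phi'(w_{T^c}).$$
Here $T$ runs over sets of positions, and the sum in the exponent is over $a\in T$ and $b\notin T$ with $a>b$. Let $\delta_i$ be the indicator of the one-letter word $i$, and let $\mathcal S$ be the $\mathbb Q(v)$-algebra generated by the $\delta_i$.

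Every element of $\mathcal S$ satisfies (R1) and (R2); these are the quantum Serre relations [18, 1.4.3], [13]. By the evident Leibniz rule, $\mathcal S$ is stable under the maps $\phi\mapsto\phi(i\,\cdot)$.

For a subposet $Q$, let $\chi_Q$ be the indicator of the color words of its linear extensions. Each color class is a chain, so a word determines at most one linear extension. These functions are the characters of the homogeneous representations of [12].

**Lemma 3.1.** *If $J\subseteq J'$ are order ideals of $\hat P$, then $\chi_{J'\setminus J}\in\mathcal S$.*

*Proof.* We have $\chi_{J'\setminus J}(w)=\chi_{J'}(aw)$, where $a$ is the word of a linear extension of $J$. So it suffices to treat ideals. Since $\chi_{\{\hat0\}}=\delta_*$, it is enough to prove
$$\delta_i\star\chi_J-v^{-1}\chi_J\star\delta_i=(v-v^{-1})\,\chi_{J\cup\{u\}}$$
whenever $J$ is a nonempty ideal to which an element $u$ of color $i$ can be added.

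Insert $i$ into a linear extension of $J$ after a prefix with color sum $p$, and put $g=-\langle p,i\rangle$. By (3.2), this insertion contributes $v^g-v^{-g}$ to the left side. By (3.1), $g=-1$ if the preceding relevant letter is $i$, and $g=1$ if the next relevant letter is $i$ or does not exist. In all other cases $g=0$.

Suppose that no relevant letter separates the new $i$ from an old $i$. Exchanging their roles gives another insertion producing the same word, with the opposite value of $g$. These terms cancel. What remains are the insertions after all relevant letters, and these are exactly the linear extensions of $J\cup\{u\}$. ∎

**Lemma 3.2.** *A function on $\mathfrak S_{\hat M}$ that satisfies (R1) and (R2), and vanishes on all words not beginning with $*$, is a multiple of $\chi_{\hat P}$.*

*Proof.* Call a word *good* if it is the word of a linear extension of an ideal, and *bad* otherwise. By (D1), if $i$ and $j$ are adjacent, then $ai$ and $aj$ are not both good.

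Let $\phi$ be the function. We show that $\phi(w)=0$ whenever $w$ has a bad prefix, by induction on the length of its shortest bad prefix $w'i$. Length one is the hypothesis. For greater length, the relevant letters of $w'$ form an initial segment of (3.1) that stops at least one $\circ$ short of the next $i$. We distinguish three cases.

**Case 1:** The segment is empty. Then (R1) moves $i$ to the front of $w$, so $\phi(w)=0$.

**Case 2:** The segment ends in $ij$, with $j$ adjacent to $i$. Using (R1), move both letters $i$ next to this $j$. This gives a word $a\,iji\,b$ with $ai$ good. The prefixes $aii$ and $aj$ are bad and shorter than $w'i$. Hence (R2) gives $\phi(w)=0$.

**Case 3:** The segment ends in $ji$. In the same way we reach a word $a\,jii\,b$ with $aj$ good. Then $ai$ is bad, and (R2) again gives $\phi(w)=0$.

Finally, any two linear extensions are connected by exchanges of consecutive incomparable elements. By (D1) and (R1), $\phi$ is constant on their words. ∎

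*Proof of Proposition 3.1.* Fix an order-preserving map $f$ with level sets $Q_0,Q_1,\dots$. It is a $(\hat P,\omega)$-partition exactly when $\omega$ is increasing on each $Q_d$. Hence (D1) gives
$$\varphi=\sum_f z^f\;\chi_{Q_0}\star\chi_{Q_1}\star\cdots.\tag{3.3}$$
By Lemma 3.1, $\varphi$ satisfies (R1) and (R2).

For (R3), note that the condition on $(\omega,f)$ says that $u\mapsto(f(u),\omega(u))$ is increasing in the lexicographic order. Suppose that $u\in P$, of color $i$, has the smallest label. Then $f(u)\ge1$. Give $u$ the largest label instead, and lower $f(u)$ by one. This operation preserves the lexicographic order and is reversible. By (3.2), the contribution of $u$ to des changes from $1$ to $1-\langle\beta,i\rangle$. This proves (R3).

The traces form the kernel of a matrix with entries in $\mathbb Q(v)[z]$. At $z=0$ the kernel has dimension at most one, by Lemma 3.2. Specialization cannot increase the rank of a matrix, so the same bound holds over $\mathbb F$. Since $\varphi\ne0$, the proof is complete. ∎

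Let $w^0\in\mathfrak S_M$ be a word in which equal letters are consecutive and the colors appear in order of increasing distance from $*$.

**Lemma 3.3.** *$\Phi_{w^0}$ is a monomial times $\prod_i[k_i]_\kappa!$, where $\kappa=v^2$.*

*Proof.* In every labelling with word $w^0$, a cover $u\lessdot u'$ is an inversion exactly when $c(u')$ is closer to $*$ than $c(u)$. Let $2f_0(u)$ be the rank of $u$ in $\hat P$ minus the distance from $c(u)$ to $*$. Then $f$ is a $(P,\omega)$-partition exactly when $f-f_0$ is nonnegative and order-preserving. Now apply (2.1). Permuting the labels within the color class $i$ produces the factor $[k_i]_\kappa!$. ∎

## 4. Positivity and symmetry of $\Phi_w$

We now construct a finite-dimensional module whose character is a trace. We use the algebras of Khovanov, Lauda and Rouquier [11, 23], called KLR algebras, together with a rotation. Such cylindrical algebras were studied by Webster [28]. The degree estimate below is modelled on the monopole formula for Coulomb branches [4].

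**Lemma 4.1.** *If $\beta=\gamma+\gamma'$, where $\gamma$ and $\gamma'$ are nonempty sums of colors, then $\langle\gamma,\gamma'\rangle\le-1$.*

*Proof.* We prove this for the color sum $\beta_J$ of every nonempty ideal $J$, by induction on $|J|$. There is nothing to prove when $|J|=1$. Suppose that adding an element of color $i$ to $J$ gives an ideal, and that $\gamma+\gamma'=\beta_J+i$.

By (3.2), $\langle\gamma+\gamma',i\rangle=1$. So we may assume that $\langle\gamma,i\rangle\ge1$ and $\langle\gamma',i\rangle\le0$. Then $i$ occurs in $\gamma$. If $\gamma=i$, then $\langle\gamma,\gamma'\rangle=-1$. Otherwise $\langle\gamma,\gamma'\rangle\le\langle\gamma-i,\gamma'\rangle\le-1$ by induction. ∎

Put $N=n+1$, and orient the tree of colors arbitrarily. Regard the $\zeta_i$ for $i\in I$ as variables, and put $\zeta_*=\prod_i\zeta_i^{-k_i}$. Let
$$V=\bigoplus_{w\in\mathfrak S_{\hat M}}\mathbb C[y_1,\dots,y_N][\zeta_i^{\pm1}:i\in I]\,1_w,$$
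and let $e_w$ be the projection onto the summand indexed by $w$. For $1\le a<N$, let $s_a$ exchange positions $a$ and $a+1$, and define
$$\psi_a(f1_w)=\begin{cases}\dfrac{s_af-f}{y_a-y_{a+1}}\,1_w,&w_a=w_{a+1},\\[2mm](y_a-y_{a+1})(s_af)\,1_{s_aw},&w_a\to w_{a+1},\\(s_af)\,1_{s_aw},&\text{otherwise.}\end{cases}$$
The operators $e_w,y_a,\psi_a$ give the standard polynomial representation of the KLR algebra. We use three facts from [11, Section 2] and [23, Section 3].

- **(K1)** Modulo products with fewer factors $\psi$, the $\psi_a$ satisfy the braid relations, square to zero, and move past polynomials by permuting the variables.
- **(K2)** The graded dimensions of the spaces $e_wL$ of a finite-dimensional graded module $L$ satisfy (R1) and (R2).
- **(K3)** On $k$ consecutive equal letters these operators generate a nil-Hecke algebra. This is a $k!\times k!$ matrix algebra over the symmetric polynomials. It has homogeneous matrix units, the lowest of degree $-k(k-1)$.

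Here $y_a$ has degree $2$, and $\psi_ae_w$ has degree $-\langle w_a,w_{a+1}\rangle$.

For every color $i$, including $*$, define the rotation
$$R\big(f(y_1,\dots,y_N)\,1_{wi}\big)=\zeta_i\,f(y_2,\dots,y_N,y_1)\,1_{iw}.$$
Then $R^N=1$. Let $\mathcal A$ be the algebra generated by $R$ and the operators above.

To grade $V$, give $1_w$ the degree $\#\{a<b:w_a\to w_b\}$. The difference $\epsilon_i=\deg1_{iw}-\deg1_{wi}$ depends only on $i$, and $\epsilon_*+\sum_i k_i\epsilon_i=0$. Putting $\deg\zeta_i=-\epsilon_i$ therefore gives $R$ degree $0$ and gives the other generators their stated degrees. The exponent of $\zeta$ defines a second grading, which we call the *weight*.

Let $e^0=e_{*w^0}$. Let $e$ be a homogeneous primitive idempotent in the product of the nil-Hecke algebras acting on $e^0V$.

**Lemma 4.2.** *We have $e\mathcal Ae=\mathbb Ce\oplus(e\mathcal Ae)_{>0}$.*

*Proof.* Put $\psi_N=R\psi_{N-1}R^{-1}$. Conjugation by $R$ permutes $\psi_1,\dots,\psi_N$ cyclically, so (K1) holds for the relations of the affine symmetric group. It follows that $\mathcal A$ is spanned by the elements $\psi_g f e_w$. Here $f\in\mathbb C[y]$, $g$ is an extended affine permutation taken modulo $R^N$, and $\psi_g$ is the product along one reduced expression of $g$.

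For $a\in[N]$ write $g(a)=\bar g(a)+N\xi_a$ with $\bar g(a)\in[N]$. In a reduced expression, strands $a<b$ cross $|\lfloor(g(b)-g(a))/N\rfloor|$ times. This number equals $|\xi_a-\xi_b|$ if $\bar g(a)<\bar g(b)$, and it is always at most $|\xi_a-\xi_b|+1$.

For the elements spanning $e^0\mathcal Ae^0$, the permutation $\bar g$ preserves each block of equal letters of $w=*w^0$. With $\ell=\sum_i\binom{k_i}2$ we obtain
$$\deg\psi_ge^0\ \ge\ -2\ell-\sum_{a<b}\langle w_a,w_b\rangle\,|\xi_a-\xi_b|\ =\ -2\ell-\sum_{d\in\mathbb Z}\langle\gamma_d,\beta-\gamma_d\rangle,$$
where $\gamma_d$ is the sum of the colors $w_a$ with $\xi_a>d$. By Lemma 4.1, this is at least $-2\ell+\max\xi-\min\xi$.

Thus $e^0\mathcal Ae^0$ lies in degrees at least $-2\ell$. In degree $-2\ell$, the vector $\xi$ is constant, $\bar g$ reverses each block, and $f$ is a scalar. So this part has dimension at most one. By (K3), $e^0\mathcal Ae^0$ contains a copy of $e\mathcal Ae$ with degrees lowered by $2\ell$. The lemma follows. ∎

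Let $\varepsilon:e\mathcal Ae\to\mathbb C$ be the homomorphism that kills the elements of positive degree. Define the bigraded $\mathcal A$-module
$$L=\mathcal Ae\,\big/\,\{a\in\mathcal Ae:\varepsilon(ba)=0\text{ for all }b\in e\mathcal A\}.$$

**Lemma 4.3.** *The module $L$ is finite-dimensional, and $\dim eL=1$.*

*Proof.* The second statement is immediate. For the first, let $C$ be the ring of polynomials over $\mathbb C[\zeta^{\pm1}]$ that are symmetric in the variables of each color. It acts on $V$ and commutes with $\mathcal A$. Over $C$, the module $V$ is free of rank $N!$ and $eV$ is free of rank one. Hence $e\mathcal Ae\subseteq C$.

Any matrix $(b_ra_s)$ with $b_r\in e\mathcal A$ and $a_s\in\mathcal Ae$ factors through $V$, so its minors of order $N!+1$ vanish. They still vanish after we apply $\varepsilon$. Therefore $\dim L\le N!$. ∎

*Proof of Theorem 2.1.* Let $\operatorname{ch}(w)$ be the graded dimension of $e_wL$, with $v$ recording the degree and $\zeta$ the weight. It satisfies (R1) and (R2) by (K2). It satisfies (R3) because $R$ is invertible. So $\operatorname{ch}$ is a trace.

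By (K3) and Lemma 4.3, $\operatorname{ch}(*w^0)$ is a monomial times $\prod_i[k_i]_\kappa!$. Proposition 3.1 and Lemma 3.3 now give a Laurent monomial $\mathfrak m$, independent of $w$, such that
$$\Phi_w=\mathfrak m\cdot\operatorname{ch}(*w).\tag{4.1}$$
Thus $\Phi_w$ is a Laurent polynomial with nonnegative integer coefficients. By its definition it has no negative powers of the $z_i$.

Finally, set $v=1$ and every $z_i=q$. The limit of $(1-q)^n\Omega_\omega$ as $q\to1$ does not depend on $\omega$. By (2.1), each of the $\prod_i k_i!$ labellings with word $w$ therefore contributes $1$ to $\Phi_w(1,1)$. ∎

*Proof of Theorem 2.2.* The substitution in the theorem inverts $v$ and fixes every $\zeta_i$. It therefore sends $\operatorname{ch}$ to another trace. By Proposition 3.1 and (4.1), it multiplies all the $\Phi_w$ by one scalar. By Lemma 3.3 this scalar is a power of $v$. If $w$ is the word of a natural labelling, then $\Phi_w(v,0)=1$. Hence the scalar is $1$. ∎

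## 5. Schur positivity of $\mathcal H_\mu$

From now on $P$ is the Young diagram of $\mu$. For $w\in\mathfrak S_M$ put
$$H_w=\prod_u(1-z^{h(u)})\sum_{w(\omega)=w}\kappa^{\operatorname{INV}(\omega)}\Omega_\omega(z).$$
Let $\operatorname{inv}_2(w)$ be the number of pairs $a<b$ with $w_a=w_b+1$. Let $d(\mu)$ be the number of pairs of cells $u<u'$ with $c(u')=c(u)-1$. In the notation of Section 2.2, $\operatorname{inv}_2(w)=A+d(\mu)-A'$. Hence
$$H_w=v^{\operatorname{inv}_2(w)-d(\mu)}\,\Phi_w.\tag{5.1}$$

Say that a filling has *type* $\mathbf m=(m_{b,i})$ if it has $m_{b,i}$ entries equal to $b$ on diagonal $i$. The word $w(\mathbf m)$ of its standardization is obtained by writing, for $b=1,2,\dots$, the blocks $i^{m_{b,i}}$ in increasing order of $i$.

Every labelling with word $w(\mathbf m)$ arises uniquely from such a standardization by permuting the labels within the blocks. These permutations do not change $\Omega_\omega$, which depends only on the inverted covers. Within each block they distribute INV according to a $\kappa$-factorial. Therefore
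$$\mathcal H_\mu=\sum_{\mathbf m}H_{w(\mathbf m)}\prod_{b,i}\frac{x_b^{m_{b,i}}}{[m_{b,i}]_\kappa!}.\tag{5.2}$$

Let $\mathbf f$ be the algebra with generators $\theta_i$ for $i\in I$, subject to the quantum Serre relations. Write $\theta_w=\theta_{w_1}\theta_{w_2}\cdots$, and put
$$\theta^{(\mathbf m)}=\theta_{w(\mathbf m)}\prod_{b,i}\frac{v^{\binom{m_{b,i}}2}}{[m_{b,i}]_\kappa!},\qquad \eta(\mathbf m)=\sum_{a<b}\sum_i m_{a,i}(m_{b,i}+m_{b,i-1}).$$

Let $U=\bigoplus_i U_i$ be a graded complex vector space with $\dim U_i=k_i$. Let $\mathfrak g_r$ be the space of its endomorphisms of degree $r$. Let $Z_{\mathbf m}$ be the smooth variety of pairs $(F,T)$, where $F$ is a graded flag of type $\mathbf m$ and $T\in\mathfrak g_1$ satisfies $TF_b\subseteq F_{b-1}$. We use two known results.

- **(G1)** (Lusztig [18, Part II].) The canonical basis of the relevant weight space of $\mathbf f$ consists of the classes of the simple equivariant perverse sheaves on $\mathfrak g_1$, with the shift acting as $v$. The element $\theta^{(\mathbf m)}$ is the class of the direct image $L_{\mathbf m}$ of $\mathbb C_{Z_{\mathbf m}}[\dim Z_{\mathbf m}]$.
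- **(G2)** (Varagnolo–Vasserot [27].) The canonical basis corresponds to the self-dual indecomposable projective modules of the KLR algebra. In particular, the character of a finite-dimensional graded module takes values in $\mathbb N[v^{\pm1}]$ on this basis.

The next proof is a hyperbolic localization argument [3], close in spirit to [7].

**Proposition 5.1.** *There are $\mathbb N[v^{\pm1}]$-combinations $\Theta_\lambda$ of canonical basis elements such that*
$$\sum_{\mathbf m}v^{\eta(\mathbf m)}\theta^{(\mathbf m)}\prod_{b,i}x_b^{m_{b,i}}=\sum_\lambda\Theta_\lambda\,s_\lambda(X).$$

*Proof.* For a weak composition $\alpha$ of $n$, let $X_\alpha$ be the smooth variety of pairs $(F,T)$, where $F$ is any flag of type $\alpha$ in $U$ and $TF_b\subseteq F_{b-1}$. Let $\pi$ be the proper map $(F,T)\mapsto T$. By Borho and MacPherson [2],
$$\pi_!\mathbb C[\dim X_\alpha]\cong\bigoplus_\lambda \mathrm{IC}_{\lambda'}^{\oplus K_{\lambda\alpha}}.\tag{5.3}$$
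Here $\mathrm{IC}_{\lambda'}$ is the intersection complex of the nilpotent orbit of type $\lambda'$, and $K_{\lambda\alpha}$ is the coefficient of $x^\alpha$ in $s_\lambda$. Restrict (5.3) to $\mathfrak g_{\ge1}$ and apply $p_!$, where $p:\mathfrak g_{\ge1}\to\mathfrak g_1$ is the projection.

To compute the left side, let $s\in\mathbb C^*$ act on $U_i$ by $s^i$, and on $T$ by conjugation followed by multiplication by $s^{-1}$. The fixed components of $X_\alpha$ are the $Z_{\mathbf m}$ with $\sum_i m_{b,i}=\alpha_b$. The set $\pi^{-1}(\mathfrak g_{\ge1})$ is filtered by their attracting cells. Let $d_+$ and $d_-$ be the numbers of positive and negative tangent weights along $Z_{\mathbf m}$. Its cell is an affine bundle of rank $d_+$ over $Z_{\mathbf m}$, and so it contributes $L_{\mathbf m}[d_--d_+]$. These contributions are pure of the same weight, so the filtration splits, as in [18, 8.1.6].

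Take a basis vector of degree $i$ in step $a$ of the flag and one of degree $j$ in a step $b>a$. They give the two tangent weights $j-i$ and $i-j-1$. These have opposite signs unless $j\in\{i,i-1\}$, in which case they are $0$ and $-1$. Hence $d_--d_+=\eta(\mathbf m)$.

The left side of (5.3) thus becomes the semisimple complex $\bigoplus_{\mathbf m}L_{\mathbf m}[\eta(\mathbf m)]$. Each $p_!(\mathrm{IC}_{\lambda'}|_{\mathfrak g_{\ge1}})$ is a summand of such a complex, so its class $\Theta_\lambda$ has the required form. Taking classes gives the coefficient of $x^\alpha$ in the proposition. ∎

*Proof of Theorem 2.3(i).* We have
$$\eta(\mathbf m)=\operatorname{inv}_2(w(\mathbf m))+\sum_i\binom{k_i}2-\sum_{b,i}\binom{m_{b,i}}2.$$
By (4.1), (5.1) and (5.2), $\mathcal H_\mu$ is therefore a monomial times the image of $\sum_\lambda\Theta_\lambda s_\lambda$ under the linear map $\theta_w\mapsto\operatorname{ch}(*w)$. In particular, $\mathcal H_\mu$ is symmetric. In each weight, this linear map is the character of a graded KLR module, namely the corresponding weight space of $\bigoplus_w e_{*w}L$. The result follows from (G2). ∎

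## 6. A degree bound

Consider a finite set of real numbers, called *sites*, no two of which differ by an integer. We work with power series in variables $Y_p$, one for each site, subject to
$$Y_{p'}Y_p=\kappa Y_pY_{p'}\quad\text{if }0<p'-p<1,\qquad Y_{p'}Y_p=Y_pY_{p'}\quad\text{if }p'-p>1.$$
Put $\mathrm e_\kappa(Y)=\sum_m Y^m/\big((1-\kappa)\cdots(1-\kappa^m)\big)$. Then $\mathrm e_\kappa(\kappa Y)=(1-Y)\,\mathrm e_\kappa(Y)$.

Let $s$ be a real number that differs from no site by an integer. Define
$$G(x)=\prod_p\mathrm e_\kappa(xY_p),\qquad E_s(x)=\sum_B(-x)^{|B|}\prod_{p\in B}Y_p.$$
The first product is taken in increasing order of $p$. The sum runs over the sets $B$ of sites greater than $s$ whose mutual distances exceed $1$. We write $E$ for $E_s$ when $s$ lies below all the sites.

Let $G^{(s)}$ be obtained from $G$ by replacing $Y_p$ with $\kappa Y_p$ for $s-1<p<s$. Finally, adjoin an invertible element $K$ with $KY_p=\kappa Y_pK$ for $p>s$ and $KY_p=Y_pK$ for $p<s$.

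Part (c) of the next lemma is a form of the symmetry theorem of Shareshian and Wachs [24]. Part (b) is a noncommutative analogue of Christoffel's formula for orthogonal polynomials.

**Lemma 6.1.** *We have:*

*(a) $G(x)^{-1}KG(x)=E_s(x)K$;*

*(b) $(x-y)E_s(x)G(y)=x\,G^{(s)}(y)E_s(x)-y\,G(y)E_{s-1}(x)$;*

*(c) $G(x)G(y)=G(y)G(x)$.*

*Proof.* We use induction on the number of sites. Let $p$ be the smallest site, and put $Y=Y_p$ and $r=p+1$. Primes refer to the system without $p$. Then $E(x)=E'(x)-xYE'_r(x)$.

In (a), the factors with sites below $s$ cancel. So it suffices to show that $G(x)^{-1}G(\kappa x)=E(x)$. The left side equals $G'(x)^{-1}(1-xY)G'(\kappa x)$. Moving $Y$ to the right removes the factor $\kappa$ from the sites below $r$. By induction we obtain $E'(x)-xE'_r(x)Y$, as required.

For (b), write $D_s$ for the left side minus the right side, and omit the arguments. We have $G'Y=YG'^{(r)}$. For $s<r$, each monomial of $E'_s-E'_r$ contains exactly one site below $r$, so
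$$E'_s\,\mathrm e_\kappa(yY)=\mathrm e_\kappa(yY)\big(E'_s-yY(E'_s-E'_r)\big).$$
We distinguish three cases.

**Case 1:** $s>r$. Then $D_s=\mathrm e_\kappa(yY)D'_s=0$.

**Case 2:** $p<s<r$. Here $G^{(s)}=\mathrm e_\kappa(yY)(1-yY)G'^{(s)}$ and $E_{s-1}=E$. Substitution gives
$$D_s=\mathrm e_\kappa(yY)\big(D'_s-yY(D'_s-D'_r)\big)=0.$$

**Case 3:** $s<p$. Now (b) says that $EG=GE$. By induction $E'G'=G'E'$, and hence $EG-GE=-\mathrm e_\kappa(yY)\,Y D'_r=0$.

For (c), the identity $G(\kappa x)=G(x)E(x)$ expresses the coefficients of $G(x)$ as polynomials in those of $E(x)$. These commute with $G(y)$ by Case 3. ∎

Write $G[X]=\prod_b G(x_b)$. Assume now that $|s|<1/4$, and that each site lies within $1/4$ of an integer, which we call its *content*. Fix an integer $k$. The *low degree* of a monomial is its degree in the variables $Y_p$ of content less than $k$.

**Proposition 6.1.** *For $X=\{x_1,\dots,x_a\}$, every monomial of $T_a=G[X]^{-1}KG[X]$ has low degree at most*
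$$N_a=\sum_{j=0}^{a-1}\max(0,k+j).$$

*Proof.* We use induction on $a$, the case $a=0$ being trivial. Put $Z=\{x_2,\dots,x_a\}$, $\xi=x_1/\kappa$ and $T'=G[Z]^{-1}KG[Z]$. By Lemma 6.1(a) and (c),
$$T_a=G(x_1)^{-1}T'G(x_1)=T'\,G[Z]^{-1}E_s(\xi)G[Z].$$
The first expression shows that the coefficient of $\xi^l$ in $T_a$ has low degree at most $l+N_{a-1}$. The same bound then holds for $W=T_a\prod_{y\in Z}(\xi-y)$.

Apply Lemma 6.1(b) to the second expression, once for each $y\in Z$. This gives
$$W=\sum_{j=0}^{a-1}\xi^{a-1-j}\,C_j\,E_{s-j}(\xi),\tag{6.1}$$
where the $C_j$ do not depend on $\xi$. Each $E_{s-j}$ has constant term $1$, and its coefficient of $\xi^l$ has degree $l$ in the $Y_p$. Comparing the coefficients of $\xi^0,\dots,\xi^{a-1}$ in turn, we find that $C_j$ has low degree at most $a-1-j+N_{a-1}$.

The sites in a monomial of $E_{s-j}$ have distinct contents, all at least $-j$. So $E_{s-j}$ has low degree at most $\max(0,k+j)$. It follows that the terms of (6.1) with $j\ge-k$ or $j=a-1$ have low degree at most $N_a$. In the other terms $E_{s-j}$ has low degree zero. Writing a superscript $>$ for the part of low degree greater than $N_a$, we get
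$$T_a^{>}\prod_{y\in Z}(\xi-y)=\sum_{j\le a-2,\ j<-k}\xi^{a-1-j}\,C_j^{>}E_{s-j}(\xi).$$

Suppose that some $C_j^{>}$ in this sum is nonzero, and take the terms of least total degree in the $Y_p$. They form a nonzero polynomial in $\xi$ of degree at most $a-1$. This polynomial vanishes at $\xi=0$ and at the $a-1$ elements of $Z$, which is impossible. Hence $T_a^{>}=0$. ∎

## 7. Symmetry and specialization of $\mathcal H_\mu$

We first transfer the identities of Section 6 to the trace $\varphi$. Orient the colors by $i\to i+1$ and $0\to*$. For $w\in\mathfrak S_{\hat M}$, let $\iota(w)$ count the pairs $a<b$ with $w_b\to w_a$. Let $\operatorname{pos}(w)$ count the positive letters to the right of $*$. Put
$$\hat\varphi(\theta_w)=v^{\iota(w)}\kappa^{\operatorname{pos}(w)}\varphi(w).$$
We regard $\hat\varphi$ as a linear function on the free algebra in the $\theta_i$ and $\theta_*$, equal to zero on all other words. By (5.1), $H_w$ equals $\hat\varphi(\theta_*\theta_w)$ times a factor independent of $w$.

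Let $\prec$ be any total order on $\hat P$, and let $r(u)$ be the position of $u$ in it. For a small $\epsilon>0$, place the cell $u$ at the site $c(u)-\epsilon r(u)$, and put $s=-\epsilon r(\hat0)$. Define a linear function $\Lambda_\prec$ as follows. Substitute
$$\theta_i\mapsto\sum_{c(u)=i}Y_u,\qquad\theta_*\mapsto K,$$
and take the coefficient of $(\prod_uY_u)K$, with the $Y_u$ in increasing order of their sites.

**Lemma 7.1.** *The coefficient of each monomial in $z$ in $\hat\varphi$ is a linear combination of the $\Lambda_\prec$.*

*Proof.* By (3.3) and Lemma 3.1, each such coefficient of $\varphi$ is a combination of products of the $\delta_i$. Every such product has the form $w\mapsto\sum_{w(\omega)=w}v^{A+A'-2S}$, with inversions taken relative to some total order $\prec$. Here $A$, $A'$ and $S$ count the inversions $(u,u')$ with $c(u)\to c(u')$, with $c(u')\to c(u)$, and with $c(u)=c(u')$, respectively.

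Since $\iota(w)-A+A'$ is constant, multiplication by $v^{\iota(w)}\kappa^{\operatorname{pos}(w)}$ gives a constant times $\sum_\omega\kappa^{A-S+\operatorname{pos}(w)}$. On the other hand, write the $Y_u$ and $K$ in the order of their labels and then sort them. This produces the factor $\kappa^{A-S+\operatorname{pos}(w)+\sum_i\binom{k_i}2}$. So the function is a multiple of $\Lambda_\prec$. ∎

Put $\mathbf G(x)=\prod_i\mathrm e_\kappa(x\theta_i)$, in increasing order of $i$, and put $\mathbf G[X]=\mathbf G(x_1)\mathbf G(x_2)\cdots$. Let $H$ be the linear function $\theta_w\mapsto H_w$. Then (5.2) reads
$$\mathcal H_\mu=(1-\kappa)^nH(\mathbf G[X]).$$

By the $q$-binomial theorem, each of the substitutions above sends $\mathbf G(x)$ to $G(x)$. By Lemma 6.1(c), $G[X]=\exp\sum_j p_j(X)B_j$ for certain commuting elements $B_j$, where $p_j$ is the power sum. Lemma 7.1 therefore gives, in plethystic notation,
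$$\mathcal H_\mu[X-X']=(1-\kappa)^nH\big(\mathbf G[X]\,\mathbf G[X']^{-1}\big),\tag{7.1}$$
and the factors $\mathbf G(\cdot)^{\pm1}$ may be taken in any order.

*Proof of Theorem 2.3(ii).* Transposition identifies the posets $\mu$ and $\mu'$ and negates the colors. Moreover,
$$\operatorname{inv}_2(w)+\operatorname{inv}_2(-w)=\sum_i k_ik_{i+1}=d(\mu)+d(\mu').$$
Hence (5.1) and Theorem 2.2 give, for every $w\in\mathfrak S_M$,
$$H^{\mu}_w(\kappa,z)=H^{\mu'}_{-w}(\kappa^{-1},z'),\tag{7.2}$$
where the superscript indicates the diagram.

Since $\mathrm e_\kappa(Y)^{-1}=\mathrm e_{1/\kappa}(Y/\kappa)$, negating the colors turns $\mathbf G(x)^{-1}$ into the series $\mathbf G(x/\kappa)$ attached to $\mu'$ and $\kappa^{-1}$. By (7.1) and (7.2),
$$\mathcal H_\mu[-X;\kappa,z]=(-1)^n\,\mathcal H_{\mu'}[X;\kappa^{-1},z'].$$
The result follows from $s_\lambda[-X]=(-1)^ns_{\lambda'}[X]$. ∎

For part (iii) we use, as in [8], the characterization of $H_\mu$ by triangularity. A symmetric function $F$ of degree $n$ is a scalar multiple of $H_\mu$ if
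$$F[X(1-t)]\in\operatorname{span}\{m_\lambda:\lambda\le\mu\},\qquad F[X(q-1)]\in\operatorname{span}\{m_\lambda:\lambda\le\mu'\},\tag{7.3}$$
where $\le$ is the dominance order. We also recall that $K_{(n)\mu}(q,t)=t^{\sum_a(a-1)\mu_a}$ and that $H_\mu(X;0,0)=s_\mu$ [19, VI.8].

*Proof of Theorem 2.3(iii).* Let $F$ be the specialization of $\mathcal H_\mu$. We treat all series as power series in $t$, with $q=\kappa t$. Below, $[\,\cdot\,]$ around a statement is $1$ if it is true and $0$ otherwise.

Moving a letter $i$ from the end of a word to its front changes $\iota$ by $k_{i-1}-k_{i+1}-[i=0]$ and changes $\operatorname{pos}$ by $-[i>0]$. Also $\langle\beta,i\rangle=2k_i-k_{i-1}-k_{i+1}-[i=0]$. By (R3), this move multiplies $\hat\varphi$ by
$$z_i\,\kappa^{\,k_i-k_{i+1}-[i\ge0]}.$$
The exponent is $0$ if a row ends on diagonal $i$, and $-1$ otherwise. In both cases the factor is $t$. Thus
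$$\hat\varphi(\theta_i\theta_w)=t\,\hat\varphi(\theta_w\theta_i)\qquad(i\in I).\tag{7.4}$$

By (7.1) and (7.4), up to a nonzero scalar we have
$$F[X(1-t)]=\hat\varphi\big(\theta_*\,\mathbf G[X]\,\mathbf G[tX]^{-1}\big)=\hat\varphi\big(\mathbf G[X]^{-1}\,\theta_*\,\mathbf G[X]\big).$$
Suppose that $x^\lambda$ occurs here. By Lemma 7.1, the monomial $x^\lambda(\prod_uY_u)K$ occurs in $G[X]^{-1}KG[X]$ for some order $\prec$.

Fix $a$, and write this element as $T_a$ conjugated by the factors $G(x_b)$ with $b>a$. Then $T_a$ contributes $\lambda_1+\dots+\lambda_a$ distinct cells. Apply Proposition 6.1 with $k=\mu_a-a+1$. It gives
$$\lambda_1+\dots+\lambda_a\le N_a+\#\{u\in\mu:c(u)\ge k\}.$$
The first $a$ rows of $\mu$ contain all the cells of content at least $k$, and exactly $N_a$ other cells. So the right side is $\mu_1+\dots+\mu_a$. This proves the first condition in (7.3).

In the same way, up to a nonzero scalar,
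$$F[X(q-1)]=\hat\varphi\big(\theta_*\,\mathbf G[X]^{-1}\mathbf G[qX]\big)=\hat\varphi\big(\mathbf G[\kappa X]\,\theta_*\,\mathbf G[X]^{-1}\big).$$
Let $G^{-}$ and $G^{+}$ be obtained from $G$ by multiplying $Y_p$ by $\kappa$ for $p<s$ and for $p>s$, respectively. Then
$$G[\kappa X]\,K\,G[X]^{-1}=K\,G^{-}[X]\,G[X]^{-1}.$$
Negating the sites and $s$, and reversing all products, defines an anti-isomorphism. It sends $G^{-}[X]G[X]^{-1}$ to the element $G[X]^{-1}G^{+}[X]=G[X]^{-1}KG[X]K^{-1}$ of the reflected system. The contents of that system are those of $\mu'$. The preceding argument therefore proves the second condition in (7.3).

Thus $F$ is a scalar multiple of $H_\mu$. For the constant filling, the $(P,\omega)$-partitions are the column-strict ones. By (2.1), the coefficient of $x_1^n$ in $F$ is therefore $t^{\sum_a(a-1)\mu_a}$ times a power of $\kappa$. So the scalar is a power of $\kappa$. At $t=0$, with $\kappa$ fixed, only the semistandard fillings contribute to $F$, and they have $\operatorname{INV}=0$. Both $F$ and $H_\mu$ then reduce to $s_\mu$. Hence the scalar is $1$. ∎

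## References

[1] A. Björner, M. L. Wachs, $q$-Hook length formulas for forests, J. Combin. Theory Ser. A 52 (1989).

[2] W. Borho, R. MacPherson, Partial resolutions of nilpotent varieties, Astérisque 101–102 (1983).

[3] T. Braden, Hyperbolic localization of intersection cohomology, Transform. Groups 8 (2003).

[4] A. Braverman, M. Finkelberg, H. Nakajima, Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II, Adv. Theor. Math. Phys. 22 (2018).

[5] E. R. Gansner, The Hillman–Grassl correspondence and the enumeration of reverse plane partitions, J. Combin. Theory Ser. A 30 (1981).

[6] M. M. Gillespie, A combinatorial approach to the $q,t$-symmetry relation in Macdonald polynomials, Electron. J. Combin. 23 (2016).

[7] I. Grojnowski, M. Haiman, Affine Hecke algebras and positivity of LLT and Macdonald polynomials, preprint (2007).

[8] J. Haglund, M. Haiman, N. Loehr, A combinatorial formula for Macdonald polynomials, J. Amer. Math. Soc. 18 (2005).

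[9] M. Haiman, Hilbert schemes, polygraphs and the Macdonald positivity conjecture, J. Amer. Math. Soc. 14 (2001).

[10] G. Hawkes, The $q,t$-symmetry of Macdonald polynomials via a bijection on fillings, arXiv:2612.15646.

[11] M. Khovanov, A. D. Lauda, A diagrammatic approach to categorification of quantum groups I, Represent. Theory 13 (2009).

[12] A. Kleshchev, A. Ram, Homogeneous representations of Khovanov–Lauda algebras, J. Eur. Math. Soc. 12 (2010).

[13] B. Leclerc, Dual canonical bases, quantum shuffles and $q$-characters, Math. Z. 246 (2004).

[14] S. J. Lee, J. Oh, B. Rhoades, Haglund's conjecture for multi-$t$ Macdonald polynomials, arXiv:2203.04590.

[15] S.-H. Liu, Mahonian and Euler-Mahonian statistics for set partitions, arXiv:2202.02089.

[16] S.-H. Liu, Mahonian statistics on words with fixed weak right-to-left minima and on permutations with a fixed descent set, arXiv:2604.18979.

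[17] N. Loehr, An outrageous bijective proof of the $q,t$-symmetry property of Macdonald polynomials, arXiv:2612.15693.

[18] G. Lusztig, Introduction to Quantum Groups, Birkhäuser, 1993.

[19] I. G. Macdonald, Symmetric Functions and Hall Polynomials, 2nd ed., Oxford University Press, 1995.

[20] P. A. MacMahon, Combinatory Analysis, Cambridge University Press, 1915–1916.

[21] H. Naruse, S. Okada, Skew hook formula for d-complete posets via equivariant K-theory, Algebr. Comb. 2 (2019).

[22] R. A. Proctor, Minuscule elements of Weyl groups, the numbers game, and d-complete posets, J. Algebra 213 (1999).

[23] R. Rouquier, 2-Kac–Moody algebras, arXiv:0812.5023.

[24] J. Shareshian, M. L. Wachs, Chromatic quasisymmetric functions, Adv. Math. 295 (2016).

[25] R. P. Stanley, Enumerative Combinatorics, Vol. 1, 2nd ed., Cambridge University Press, 2012.

[26] J. R. Stembridge, Minuscule elements of Weyl groups, J. Algebra 235 (2001).

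[27] M. Varagnolo, E. Vasserot, Canonical bases and KLR-algebras, J. Reine Angew. Math. 659 (2011).

[28] B. Webster, Coherent sheaves and quantum Coulomb branches II: quiver gauge theories and knot homology, preprint (2022).
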